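\documentclass[letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\OP}{O_{\mathbf P}}

\title{On the scaling limit of random Tamari intervals and of the three Schnyder trees of random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chapuy proved that, in a uniform Tamari interval of size $n$, the height of a uniformly chosen point has order $n^{3/4}$, and he found its limit law. We prove that the whole interval has a scaling limit. The two paths converge jointly and uniformly to $(H/3,H)$, where $H$ is a random continuous function whose law at each fixed abscissa is explicit.

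The largest gap between the upper path and three times the lower path has order exactly $n^{9/16}(\log n)^{1/4}$. When the paths are compared at up-steps of equal rank, the gap has order $n^{1/2}$, converges as a process, and is standard Gaussian at a uniform rank. This settles two conjectures of Chapuy.

We also show that the three trees of the canonical Schnyder wood of a uniform triangulation converge to one and the same continuum tree.
\end{abstract}

\section{Introduction and main results}

A \emph{Dyck path of size $n$} is a nonnegative walk from $0$ to $0$ with $2n$ steps $\pm1$. When a down-step is immediately followed by an up-step, one can move it to the other side of the excursion that this up-step opens. Declaring the new path larger generates the \emph{Tamari order}. A \emph{Tamari interval} is a pair $P\leq Q$, and we write $\cI_n$ for the set of intervals of size $n$. Chapoton~\cite{Chapoton} showed that
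\begin{equation}\label{eq:count}
|\cI_n|=\frac{2}{n(n+1)}\binom{4n+1}{n-1}\sim\frac{16}{27}\sqrt{\frac{3}{2\pi}}\;n^{-5/2}\rho^{-n},\qquad \rho:=\frac{27}{256}.
\end{equation}
The same numbers count rooted simple planar triangulations with $n$ inner vertices~\cite{Tutte}. Bernardi and Bonichon~\cite{BB} explained this by a bijection based on Schnyder woods.

\subsection{Main results}

Let $(P_n,Q_n)$ be uniform in $\cI_n$. For a path $P$, we write $P(i)$ for its height at abscissa $i$ (interpolated linearly), and $\tilde P(j)$ for the height at which its $j$-th up-step starts. Let $I_n$ and $J_n$ be uniform in $[0..2n]$ and $[n]$ respectively, independently of the interval.

Chapuy~\cite{Chapuy} proved that $n^{-3/4}Q_n(I_n)\to Z$ and $n^{-3/4}P_n(I_n)\to Z/3$ in law. Here $Z^4$ is the product of independent $\beta(\frac13,\frac16)$ and $\Gamma(\frac23,\frac12)$ variables, the Gamma law being given by its shape and scale. He also proved that $\tilde Q_n(J_n)-3\tilde P_n(J_n)$ has second moment $O(n)$. He conjectured that this difference is asymptotically Gaussian, and that $P_n(I_n)/Q_n(I_n)\to\frac13$ in probability.

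Our first result replaces the random point by the entire pair of paths.

\begin{theorem}\label{thm:main}
There is a random continuous function $H:[0,1]\to\mathbb R_+$ such that, in law for the uniform topology,
\[
\left(\frac{P_n(2n\tau)}{n^{3/4}},\frac{Q_n(2n\tau)}{n^{3/4}}\right)_{\tau\in[0,1]}\longrightarrow\left(\frac13H,\,H\right).
\]
All moments of $n^{-3/4}\max Q_n$ are bounded, and $H$ is almost surely H\"older of every exponent less than $3/4$. For every fixed $\tau\in[0,1]$,
\begin{equation}\label{eq:fixed}
H(\tau)\overset{(d)}{=}\big(4\tau(1-\tau)\big)^{3/4}\,(X_1X_2)^{1/4},
\end{equation}
where $X_1\sim\beta(\frac56,\frac16)$ and $X_2\sim\Gamma(\frac76,\frac12)$ are independent.
\end{theorem}

In particular the conjecture on the ratio holds. The error term can be found up to constant factors.

\begin{theorem}\label{thm:gap}
For every $\varepsilon>0$ there is $C$ such that, for $n$ large enough, with probability at least $1-\varepsilon$,
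\[
C^{-1}n^{9/16}(\log n)^{1/4}\leq\max_i|Q_n(i)-3P_n(i)|\leq C\,n^{9/16}(\log n)^{1/4}.
\]
\end{theorem}

The exponent $\frac9{16}=(\frac34)^2$ comes from a horizontal shift of order $n^{3/4}$ between the two paths. Comparing up-steps of equal rank removes this shift and reveals a second process.

\begin{theorem}\label{thm:gauss}
There is a random continuous function $B$ such that, jointly with the convergence of Theorem~\ref{thm:main} and for the uniform topology,
\[
\left(\frac{\tilde Q_n(\lceil n\tau\rceil)-3\tilde P_n(\lceil n\tau\rceil)}{\sqrt n}\right)_{\tau\in(0,1]}\longrightarrow B .
\]
Moreover, $n^{-1/2}\big(\tilde Q_n(J_n)-3\tilde P_n(J_n)\big)$ converges in law to a standard Gaussian variable.
\end{theorem}

We now describe the law of $(H,B)$. Fix $k\geq1$ and indeterminates $\eta,q_1,\dots,q_k,\theta_1,\dots,\theta_k$. For a nonempty set $I\subset[k]$ of consecutive integers, put $q_I=\sum_{j\in I}q_j$ and $\theta_I=\sum_{j\in I}\theta_j$, and let
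\[
\psi(\eta)=4\eta\sqrt{1+\eta},\qquad \Psi_I(\eta)=q_I+\tfrac12\psi(\eta)+\tfrac12\psi(\eta-\theta_I).
\]
Let $\eta_I$ be the unique power series in $q,\theta$ without constant term such that $\Psi_I(\eta_I)=0$. Define power series $\nu_I$ and $g_I$ by induction on $|I|$:
\[
\nu_I(\eta)=\begin{cases}-\eta-\frac13&\text{if }|I|=1,\\[1mm] \sum_{I=JK}g_J(\eta-\theta_K)\,g_K(\eta)&\text{if }|I|\geq2,\end{cases}
\qquad g_I(\eta)=\frac{\nu_I(\eta_I)-\nu_I(\eta)}{\Psi_I(\eta)}.
\]
The sum is over the cuts of $I$ into a nonempty left part $J$ and a nonempty right part $K$.

\begin{theorem}\label{thm:moments}
Let $U_1<\dots<U_k$ be the order statistics of $k$ independent uniform points of $[0,1]$, independent of $(H,B)$. For integers $a_j,b_j\geq0$, and with $d=\sum_j(3a_j+2b_j)$,
\begin{equation}\label{eq:moments}
\E\prod_{j=1}^k\frac{H(U_j)^{a_j}B(U_j)^{b_j}}{a_j!\,b_j!}=\frac{9\sqrt\pi}{2}\,k!\left(\frac43\right)^k\left(\frac23\right)^{d/4}\frac{[q^a\theta^b]\,\nu_{[k]}(\eta_{[k]})}{\Gamma(k-\frac32+\frac d4)},
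\end{equation}
where $1/\Gamma(0)=0$. These identities characterize the law of the continuous process $(H,B)$.
\end{theorem}

Finally we turn to triangulations. It is shown in~\cite{Chapuy} that the height of a uniform vertex in each of the three canonical Schnyder trees, divided by $n^{3/4}$, converges to $Z/3$. We show that the three trees carry asymptotically the same metric. We write $Y_n=\OP(y_n)$ if $Y_n/y_n$ is tight.

\begin{theorem}\label{thm:schnyder}
Let $(T_0,T_1,T_2)$ be the minimal Schnyder wood of a uniform rooted simple triangulation with $n$ inner vertices. Let $h_i$ and $d_i$ be the height and the graph distance in $T_i$. For all $i,j$, with maxima taken over inner vertices,
\[
\max_v|h_i(v)-h_j(v)|+\max_{u,v}|d_i(u,v)-d_j(u,v)|=\OP(n^{1/2}\log n).
\]
Consequently, after dividing distances by $n^{3/4}$, the triple $(T_0,T_1,T_2)$ converges in law for the Gromov--Hausdorff topology to $(\mathcal T,\mathcal T,\mathcal T)$, where $\mathcal T$ is the real tree coded by $H/3$.
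\end{theorem}

\subsection{A method to take the scaling limit of a catalytic equation}\label{sec:method}

To compute moments with any number of marked points, we run the kernel method in a ring where the scaling limit is a specialization. Define power series $z$ and $\delta$ in $t$, and a ring $\cR\subset\mathbb Q((t))$, by
\[
t=z(1-z)^3,\quad z(0)=0,\qquad\delta=\sqrt{1-4z},\qquad\cR=\mathbb Q[\delta,z^{-1},(1-z)^{-1}].
\]
Since $z=(1-\delta^2)/4$, the elements of $\cR$ are rational functions of $\delta$ that are regular at $\delta=0$. In Sections~\ref{sec:exact} and~\ref{sec:moments}, \emph{$O(\delta^r)$ denotes $\delta^r$ times a formal power series with coefficients in $\cR$}. This is a purely algebraic notion. The following lemma turns it into asymptotics.

\begin{lemma}\label{lem:transfer}
Let $F$ be a power series in $t$ such that $F\in\delta^{-r}(c+\delta\cR)$, with $r\in\mathbb Z$ and $c\in\mathbb Q$. Then
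\[
[t^n]F=\rho^{-n}n^{r/4-1}\left(\frac{c\,(2/3)^{r/4}}{\Gamma(r/4)}+o(1)\right).
\]
\end{lemma}
\begin{proof}
By~\cite[Thm.~VI.6]{FS}, $z$ is analytic in a $\Delta$-domain at $\rho$, and $\delta^4\sim\frac32(1-t/\rho)$ as $t\to\rho$. The equation $t=z(1-z)^3$ shows that $z\notin\{0,1,\frac14\}$ when $t\notin\{0,\rho\}$. Hence $F$ is analytic in the same domain, and the transfer theorems of~\cite[Ch.~VI]{FS} apply.
\end{proof}

\subsection{Comments, questions, and plan of the paper}

It is announced in~\cite{Chapuy} that the theory of Bertoin, Curien and Riera~\cite{BCR} will describe the limit of the upper path through a conditioned self-similar Markov tree. Contat and Curien~\cite{CC} have since proved that the trees attached to a large class of positive catalytic equations converge to the Brownian growth-fragmentation tree. Their theorem concerns Boltzmann trees of random size whose root label tends to infinity. It does not address contour functions at fixed size, nor the lower path. We expect that $H$ codes a unit-mass version of their tree, up to a constant factor. We neither prove nor use this identification.

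Several of our tools come from earlier work. The equation with one marked point and its solution by the kernel method are from~\cite{Chapuy}. Reading a random walk along the branches of a catalytic decomposition tree is the central idea of~\cite{CC}. Identifying a contour process by sampling it at uniform times goes back to Aldous~\cite{Aldous}, and Lemma~\ref{lem:lindley} is in the spirit of Marckert and Mokkadem~\cite{MM}. The way in which the three monochromatic paths of an extremal Schnyder wood are attached to one another was described by Addario-Berry, Hogan, Michel and Scott~\cite{ABHMS}. Our cutting along these paths resembles Krikun's skeleton decomposition~\cite{Krikun}.

The Gaussian variable of Theorem~\ref{thm:gauss} does not arise in our proof from a central limit theorem. It comes from a sum of heavy-tailed terms, and it is not independent of the height: \eqref{eq:moments} gives $\E[H(U)B(U)^2]=\frac76\E[H(U)]$ for a uniform $U$. A bijective explanation would be welcome. We also leave open the limit law of $Q_n(I_n)-3P_n(I_n)$, and the case of $m$-Tamari intervals.

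In Section~\ref{sec:exact} we solve the counting problem with $k$ marked abscissas. Section~\ref{sec:tight} proves tightness. In Section~\ref{sec:moments} we identify the limit and compute its marginals. Section~\ref{sec:lower} deals with the lower path, and Section~\ref{sec:schnyder} with Schnyder woods. The letters $c,C$ denote positive constants that may change from line to line, and ``w.h.p.'' means with probability tending to $1$.

\section{Marked abscissas: exact solution}\label{sec:exact}

\subsection{The classical equation and its solution, after \cite{Chapoton,BMFPR}}

We use the classical decomposition in iterated form, which gives a variant of the description trees of~\cite{CS}. Let $f$ be a finite sequence of plane trees with an integer $\kappa(w)\geq0$ on each vertex $w$. Write $|f|$ for its number of vertices, and $c(f)=\sum_w(1-\kappa(w))$. We call $f$ a \emph{forest} if the subtree rooted at each vertex has $c\geq1$. Its \emph{contour} is the Dyck path that goes up when the depth-first traversal enters a vertex, and down when it leaves one.

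We build a sequence $f^\flat$ of $c(f)$ plane trees on the same vertices, with the same depth-first order. Suppose that $f$ is a single tree with root $w$, and that deleting $w$ leaves the forest $f'$. Then $\kappa(w)\leq c(f')$, and $f^\flat$ is obtained from $(f')^\flat$ by grafting its first $\kappa(w)$ trees on $w$ and leaving the others to the right of $w$. If $f$ has several trees, we concatenate the results. Let
\[
G(x)\equiv G(t,x)=\sum_ft^{|f|}x^{c(f)}.
\]

\begin{proposition}[\cite{Chapoton,BMFPR}]\label{prop:classical}
Let $P$ be the contour of $f^\flat$ and $Q$ the contour of $f$. Then $f\mapsto(P,Q)$ is a bijection from forests with $n$ vertices to $\cI_n$. Moreover $G(1)=(1-2z)/(1-z)^3$, and for $1\leq j\leq m$,
\begin{equation}\label{eq:brown}
[t^mx^j]G=\frac{j\,(4m-2j-1)!}{(3m-j+1)!\,(m-j)!}\binom{2j+2}{j+1}.
\end{equation}
\end{proposition}

Here $c(f)+1$ is the number of contacts of $P$, so $xG(x)$ is the series $F(x)$ of~\cite{Chapuy}. Choosing $\kappa$ at the root of a tree is described by the operator
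\[
\nabla:x^c\mapsto x+\dots+x^{c+1},\qquad\text{that is,}\qquad\nabla F(x)=x\,\frac{xF(x)-F(1)}{x-1}.
\]
Thus $G=1+tG\,\nabla G$. With $\xi=(1-z)x$, this reads $tx^2G^2-((1+2z)\xi-1)G+x-1=0$. The discriminant is $(1-\xi)^2(1-4z\xi)$, so that
\begin{equation}\label{eq:G}
G=\frac{(1+2z)\xi-1+(1-\xi)\sqrt{1-4z\xi}}{2z(1-z)\xi^2},\qquad
\phi(x):=\frac{tx^2G^2}{x-1}=1+\frac{G\,(1-\xi)\sqrt{1-4z\xi}}{x-1}.
\end{equation}

\subsection{The enriched equation}

We follow a second walk $\Lambda$ along the contour of $f$. It starts at $0$, moves by $-1$ when the contour enters a vertex, and moves by $2-\kappa(w)$ when the contour leaves $w$. Its increment over a complete subtree $T$ is $c(T)$. We will see in Section~\ref{sec:lower} that $\Lambda$ approximates $\tilde Q-3\tilde P$.

Put $s_j=e^{\delta^3q_j}$ and $y_j=e^{\delta^2\theta_j}$, and write $s_I,y_I$ for the products over $j\in I$. Define
\[
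G_I(x)=\sum_ft^{|f|}x^{c(f)}\sum_{(i_j)_{j\in I}}\prod_{j\in I}s_j^{Q(i_j)}y_j^{\Lambda(i_j)},
\]
where the inner sum is over weakly increasing families of abscissas in $[0..2|f|]$. We also set
\[
\sigma_I=\frac{ts_I}{y_I},\qquad W_I=G(xy_I)G(x),\qquad\phi_I=\frac{\sigma_Ix^2W_I}{x-1},\qquad A_I=\mathbf 1_{|I|=1}+\sigma_I\nabla G_I .
\]

\begin{proposition}
Let $N_I=G(xy_I)\sum_{I=JK}A_J(xy_K)G_K(x)$, the sum being over cuts into two nonempty parts. Let $V_I=xN_I/\phi_I$ if $|I|\geq2$, and $V_I=(1-1/x)/\sigma_I$ if $|I|=1$. Then $G_I=W_IA_I+N_I$, and
\begin{equation}\label{eq:kernel}
(\phi_I-1)\,G_I(x)=\frac{\phi_I}{x}\big(G_I(1)-V_I\big).
\end{equation}
\end{proposition}
\begin{proof}
If the first mark is at height $0$, let $J$ consist of this mark alone. Otherwise it lies inside a tree, and we let $J$ be the set of marks inside that tree. These two kinds of objects are counted by the two terms of $A_J$, because adding a root shifts $Q$ by $1$ and $\Lambda$ by $-1$.

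Each complete tree $T$ adds $c(T)$ to the value of $\Lambda$ at all later marks. So the unmarked forest before our object contributes $G(xy_I)$, and the object itself contributes $A_J(xy_K)$, where $K=I\setminus J$. What follows contributes $G_K(x)$, or $G(x)$ if $K$ is empty. This gives $G_I=W_IA_I+N_I$. Expanding $\nabla G_I$ gives~\eqref{eq:kernel}.
\end{proof}

\subsection{Solution}

We make the substitution
\[
x=\frac{1-\delta^2\eta}{1-z},\qquad\text{that is,}\qquad\xi=1-\delta^2\eta .
\]
All our identities then hold in $\mathbb Q((t))[[\eta,q,\theta]]$, and $x$ and $x-1$ are units of $\cR[[\eta]]$. Multiplying $x$ by $y_K$ amounts to replacing $\eta$ by $y_K\eta-(y_K-1)/\delta^2=\eta-\theta_K+O(\delta^2)$, which has no constant term.

\begin{proposition}\label{prop:solution}
We have $G_I(x)=\frac43\,4^{|I|}\delta^{3-4|I|}(g_I+O(\delta))$, and
\begin{align*}
G_I(1)&=\tfrac{16}9\,4^{|I|}\delta^{6-4|I|}\big(\nu_I(\eta_I)+O(\delta)\big)&&\text{if }|I|\geq2,\\
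\sigma_IG_I(1)&=\tfrac14+\tfrac34\delta^2\big(\nu_I(\eta_I)+O(\delta)\big)&&\text{if }|I|=1.
\end{align*}
\end{proposition}
\begin{proof}
We have $(1-\xi)\sqrt{1-4z\xi}=\delta^3\eta\sqrt{1+4z\eta}$. By~\eqref{eq:G}, $G$ is a unit of $\cR[[\eta]]$, and
\begin{equation}\label{eq:phi}
G=\tfrac43+O(\delta^2),\qquad\phi=1+\delta^3\psi(\eta)+O(\delta^4).
\end{equation}
Next,
\[
\phi_I^2=s_I^2\cdot y_I^{-4}\,\frac{xy_I-1}{x-1}\cdot\phi(x)\phi(xy_I).
\]
The middle factor is $1+O(\delta^4)$, because $x/(x-1)=4+O(\delta^2)$. Since $\phi_I$ has constant term $1$, we get
\[
\phi_I=1+\delta^3\Psi_I+O(\delta^4).
\]
The series $\delta^{-3}(\phi_I-1)$ has no constant term, and its coefficient of $\eta$ is $1/z$, a unit of $\cR$. It is therefore a unit times $\eta-E_I$, for a unique $E_I\in\cR[[q,\theta]]$ without constant term. Setting $\delta=0$ shows that $E_I=\eta_I+O(\delta)$. Substituting $\eta=E_I$ in~\eqref{eq:kernel} gives
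\begin{equation}\label{eq:solved}
G_I(1)=V_I(E_I),\qquad G_I(x)=\frac{\phi_I}{x}\cdot\frac{V_I(E_I)-V_I(\eta)}{\phi_I-1}.
\end{equation}
Division by $\eta-E_I$ keeps coefficients in $\cR$, so the last denominator costs exactly a factor $\delta^{-3}$.

We conclude by induction on $|I|$. If $|I|=1$, then $\sigma_IV_I=1-1/x=\frac14+\frac34\delta^2\nu_I+O(\delta^4)$, and $\sigma_I=\rho+O(\delta)$ does not depend on $\eta$. The claims follow from~\eqref{eq:solved}.

For $|I|\geq2$, we add to the induction the claim
\[
N_I=\tfrac43\,4^{|I|}\delta^{6-4|I|}(\nu_I+O(\delta)).
\]
For smaller sets $J$, the induction gives $A_J=(G_J-N_J)/W_J=\frac34\,4^{|J|}\delta^{3-4|J|}(g_J+O(\delta))$. Inserting this in the definition of $N_I$ proves the claim on $N_I$. The other claims follow again from~\eqref{eq:solved}.
\end{proof}

\section{Upper path: tightness}\label{sec:tight}

Let $f_n$ be the forest of $(P_n,Q_n)$, and $\Lambda_n$ its second walk. Put
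\[
H_n(\tau)=n^{-3/4}Q_n(2n\tau),\qquad B_n(\tau)=n^{-1/2}\Lambda_n(2n\tau).
\]

\subsection{The spine}

Take a forest $f$ of size $n$ and an abscissa $i$, and put $h=Q(i)+1$. Graft $f$ on an extra root. Let $w_1$ be the vertex at which the traversal stands at time $i$, and let $w_2,\dots,w_h$ be its ancestors, so that $w_h$ is the extra root.

Among the subtrees rooted at children of $w_r$, those already explored at time $i$ form a forest $L_r$, and those not yet entered form a forest $R_r$. Put $\kappa_r=\kappa(w_r)$ for $r<h$, and $\kappa_h=c(f)+1$. We call $(L_r,R_r,\kappa_r)_{r\leq h}$ the \emph{spine} of $(f,i)$. Write
\[
\lambda_r=c(L_r),\quad\mu_r=c(R_r),\quad S_r=\sum_{u\leq r}(\lambda_u+\mu_u+1-\kappa_u),\quad M_r=\sum_{u\leq r}(|L_u|+|R_u|+1).
\]
For $r<h$, $S_r$ is the value of $c$ on the subtree rooted at $w_r$. Hence pairs $(f,i)$ are in bijection with sequences of triples such that
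\begin{equation}\label{eq:exc}
S_1,\dots,S_{h-1}>0,\qquad S_h=0,\qquad M_h=n+1 .
\end{equation}

At $t=\rho$ we have $z=\frac14$, and~\eqref{eq:G} gives $G(\rho,\frac43)=\frac43$. We can thus define a law $\PP$ under which all the $L_r,R_r,\kappa_r$, for $r\geq1$, are independent, with
\[
\PP(L_r=f)=\PP(R_r=f)=\tfrac34\rho^{|f|}(\tfrac43)^{c(f)},\qquad\PP(\kappa_r=j)=\tfrac14(\tfrac34)^j .
\]
We drop the index $r$ when it does not matter. By~\eqref{eq:G},
\begin{equation}\label{eq:pgf}
\EE[\xi^\lambda]=1-\frac{\varsigma^2}{(1+\varsigma)^2},\qquad\varsigma=\sqrt{1-\xi},\quad0\leq\xi\leq1.
\end{equation}
So $\EE\lambda=\EE\mu=1$, while $\EE\kappa=3$.

A single triple has probability $\rho^{|L|+|R|+1}(\frac43)^{\lambda+\mu+1-\kappa}$. Thus every sequence satisfying~\eqref{eq:exc} has probability $\rho^{n+1}$. Together with~\eqref{eq:count}, this proves the following lemma.

\begin{lemma}\label{lem:dom}
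The law of the spine of $(f_n,I_n)$ is at most $Cn^{3/2}$ times $\PP$ restricted to~\eqref{eq:exc}. In particular, let $\mathcal E_n$ be a set of finite sequences of triples. If the $\PP$-probability that some initial segment lies in $\mathcal E_n$ is $O(n^{-3})$, then w.h.p.\ no spine of $f_n$ lies in $\mathcal E_n$.
\end{lemma}

\subsection{Estimates for independent steps}

\begin{lemma}\label{lem:step}
For $\ell\geq1$ and $p\geq2$,
\begin{equation}\label{eq:tails}
c\ell^{-3/4}\leq\PP(|L|>\ell)\leq C\ell^{-3/4},\quad\EE[\lambda;|L|>\ell]\leq C\ell^{-1/4},\quad\EE[\lambda^p;|L|\leq\ell]\leq C_p\ell^{p/2-3/4}.
\end{equation}
For $h\geq1$,
\begin{equation}\label{eq:local}
\sup_{a,b}\ \PP\Big(\sum_{r\leq h}\lambda_r=a,\ \sum_{r\leq h}|L_r|=b\Big)\leq Ch^{-2}.
\end{equation}
Finally, $c(f_n)=\OP(1)$.
\end{lemma}
\begin{proof}
For $1\leq j\leq m$, formula~\eqref{eq:brown} can be rewritten as
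\[
\pi(m,j):=\PP(|L|=m,\lambda=j)=\frac34\cdot\frac{j\,4^{-j}\binom{2j+2}{j+1}}{(4m-2j)(3m-j+1)}\;\PP\big(\mathrm{Bin}(4m-2j,\tfrac14)=m-j\big).
\]
The binomial variable has mean $m-j/2$. Hence $\pi(m,j)\leq Cj^{1/2}m^{-5/2}e^{-cj^2/m}$, and $\pi(m,j)\geq cj^{1/2}m^{-5/2}$ when $j\leq\sqrt m$. Summing gives~\eqref{eq:tails}. By~\eqref{eq:count} we also get $\mathbf P(c(f_n)=j)\leq Cj^{1/2}(\frac34)^j$, which proves the last claim.

For~\eqref{eq:local}, let $\chi(\alpha,\beta)=\EE e^{i\alpha\lambda+i\beta|L|}$. An independent copy of $L$ is empty with probability $\frac34$, so
\[
1-|\chi|^2\geq\tfrac34\,\EE[1-\cos(\alpha\lambda+\beta|L|)].
\]
Suppose that $r=\max(|\alpha|,|\beta|^{1/2})$ is small, and consider the box $\frac1{4r}\leq j\leq\frac1{2r}$, $\frac1{4r^2}\leq m\leq\frac1{r^2}$. It has at least $cr^{-3}$ points. At each of them $\pi(m,j)\geq cr^{9/2}$ and $|\alpha j+\beta m|\leq\frac32$. The average of $(\alpha j+\beta m)^2$ over the box is at least the variance of $\alpha j+\beta m$, which is at least $c$. Thus $1-|\chi|^2\geq cr^{3/2}$.

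The support of $(|L|,\lambda)$ contains $(0,0)$, $(1,1)$ and $(2,1)$, so $|\chi|<1$ on $[-\pi,\pi]^2\setminus\{0\}$. Therefore $|\chi|\leq\exp(-c|\alpha|^{3/2}-c|\beta|^{3/4})$ on this square. Fourier inversion gives~\eqref{eq:local}.
\end{proof}

Given $\ell$, let $\bar\mu_r$ be the value of $c$ on the longest prefix of $R_r$ that consists of whole trees and has at most $\ell$ vertices. Define $\bar\lambda_r$ in the same way from the suffixes of $L_r$. Then $0\leq\bar\mu\leq\mu$, and $\bar\mu=\mu$ if $|R|\leq\ell$.

A given forest $f$ is a prefix of $R$ with probability $\frac43\PP(R=f)$. By~\eqref{eq:tails}, each of the three variables $\zeta=\bar\lambda-1$, $\bar\mu-1$, $3-\kappa$ therefore satisfies $|\EE\zeta|\leq C\ell^{-1/4}$ and $\EE|\zeta|^p\leq C_p\ell^{p/2-3/4}$ for $p\geq2$. Put $N=\lceil\ell^{3/4}\rceil$. The inequalities of Doob and Rosenthal give, for all integers $b\geq1$,
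\begin{equation}\label{eq:rosenthal}
\Big\|\max_{r\leq bN}|\zeta_1+\dots+\zeta_r|\Big\|_p\leq C_p\,b\,\ell^{1/2}.
\end{equation}

\subsection{Increments}

\begin{proposition}\label{prop:incr}
For $p\geq4$ and $1\leq\ell\leq2n$,
\[
\frac1n\sum_{i=0}^{2n-\ell}\E\left[\left(\frac{|Q_n(i+\ell)-Q_n(i)|}{\ell^{3/4}}+\frac{|\Lambda_n(i+\ell)-\Lambda_n(i)|}{\ell^{1/2}}\right)^p\right]\leq C_p\left(\frac n\ell\right)^{3/2}.
\]
\end{proposition}
\begin{proof}
Given $h$ triples, an \emph{arc} is a run of at most $h$ cyclically consecutive indices in $[h]$. It is \emph{light} if $|R_u|\leq\ell$ for all its indices $u$, except possibly the last one. Put
\[
\Theta=\max_{\mathcal A\text{ light}}\left(\frac{|\mathcal A|}{\ell^{3/4}}+\frac1{\ell^{1/2}}\Big|\sum_{u\in\mathcal A}(\bar\mu_u-1)\Big|+\frac1{\ell^{1/2}}\Big|\sum_{u\in\mathcal A}(3-\kappa_u)\Big|\right).
\]
Define $\Theta'$ in the same way with $L,\bar\lambda$ in place of $R,\bar\mu$.

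\emph{Reduction to $\Theta$.} Let $i'$ be the last time in $[i,i+\ell]$ at which $Q$ is minimal, and let $r=Q(i)-Q(i')$. Between $i$ and $i'$, the contour explores $R_u$ and leaves $w_u$ for $u=1,\dots,r$, and then explores a prefix of $R_{r+1}$. All these forests have at most $\ell$ vertices. Thus
\[
0\leq\Lambda(i')-\Lambda(i)-\sum_{u\leq r}\big((\bar\mu_u-1)+(3-\kappa_u)\big)\leq\bar\mu_{r+1}.
\]
Similarly, $\Lambda(i+\ell)-\Lambda(i')$ is the sum of $\bar\lambda_u-1$ over the first $Q(i+\ell)-Q(i')$ indices of the spine of $i+\ell$, and these form a light arc for $\Theta'$. So the quantity raised to the power $p$ in the statement is at most $1+2\Theta(i)+\Theta'(i+\ell)$. Reflecting forests exchanges $\Theta$ and $\Theta'$. It therefore suffices to show that $\E[\Theta(I_n)^p]\leq C_p(n/\ell)^{3/2}$.

The variable $\Theta$ is invariant under cyclic shifts. A sequence with $S_h=0$ has at most one shift satisfying $S_1,\dots,S_{h-1}>0$. By Lemma~\ref{lem:dom},
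\[
\E[\Theta(I_n)^p]\leq Cn^{3/2}\sum_{h\geq1}\frac{e_h}h,\qquad e_h:=\EE[\Theta^p;\,S_h=0,\,M_h=n+1].
\]
We show that the sum is $O(N^{-2})$, which is $O(\ell^{-3/2})$.

\emph{Long spines, $h\geq N$.} The variable $\Theta$ does not depend on the forests $L_u$. So~\eqref{eq:local} gives $e_h\leq Ch^{-2}\EE[\Theta^p]$. A light arc is the union of at most two light intervals of $[h]$. Cover $[h]$ by $\lceil h/N\rceil$ blocks of length $N$.

A light interval starting in $[1,N]$ is contained in $[1,T]$, where $T$ is the first index after $N$ with $|R_T|>\ell$. By~\eqref{eq:tails}, $\PP(T>bN)\leq e^{-c(b-1)}$. We sum over the values of $\lceil T/N\rceil$, using Cauchy--Schwarz and~\eqref{eq:rosenthal}. This shows that the intervals starting in a given block contribute at most $C_p$ to $\EE[\Theta^p]$. Hence $e_h\leq C_p/(hN)$, and $\sum_{h\geq N}e_h/h\leq C_pN^{-2}$.

\emph{Short spines, $h<N$.} Consider the three sequences $\lambda_u-1$, $\mu_u-1$ and $3-\kappa_u$, without truncation. Let $Y$ be the largest absolute value of the sum of one of them over an arc. Then $\Theta\leq\ell^{-3/4}h+\ell^{-1/2}(2Y+1)$.

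Cut $[h]$ into two halves. Let $Y_1$ and $Y_2$ be the largest negative parts of such a sum over a subinterval of the first and of the second half, respectively. When $S_h=0$, the three sequences have total sum zero. So each sum over an arc is both a sum of at most two sums over intervals, and the opposite of a sum of at most four of them. Hence $Y\leq4(Y_1+Y_2)$.

Truncation can only increase negative parts. Applying~\eqref{eq:rosenthal} with truncation level $\lceil h^{4/3}\rceil$ gives $\|Y_1\|_p+\|Y_2\|_p\leq C_ph^{2/3}$. For each of $Y_1$ and $Y_2$, we apply~\eqref{eq:local} to the other half (this is not needed if $h=1$). We obtain $e_h\leq C_ph^{-2}(h/N)^{2p/3}$. Since $p\geq4$, this gives $\sum_{h<N}e_h/h\leq C_pN^{-2}$.
\end{proof}

\begin{corollary}\label{cor:tight}
For $\gamma<\frac34$ and $\gamma'<\frac12$, the $\gamma$-H\"older norm of $H_n$ and the $\gamma'$-H\"older norm of $B_n$ are bounded in every $L^p$, uniformly in $n$. In particular, $(H_n,B_n)$ is tight.
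\end{corollary}
\begin{proof}
By Proposition~\ref{prop:incr} and linear interpolation, for all $u\in(0,1)$,
\[
\E\int_0^{1-u}|H_n(\tau+u)-H_n(\tau)|^p\,d\tau\leq C_pu^{3p/4-3/2}.
\]
The same holds for $B_n$ with exponent $p/2-3/2$. For a continuous function $F$, the inequality of Garsia, Rodemich and Rumsey~\cite{GRR} bounds the $p$-th power of the $\gamma$-H\"older seminorm by a constant times
\[
\iint\frac{|F(\tau)-F(\tau')|^p}{|\tau-\tau'|^{2+\gamma p}}\,d\tau\,d\tau' .
\]
It remains to take $p$ large and to note that $H_n(0)=B_n(0)=0$.
\end{proof}

\section{Asymptotics of moments}\label{sec:moments}

In this section we prove that $(H_n,B_n)$ converges to a process $(H,B)$ that satisfies Theorem~\ref{thm:moments} and~\eqref{eq:fixed}.

\subsection{Proof of Theorem~\ref{thm:moments}}

Let $(H,B)$ be a subsequential limit. The sum of $\prod_jQ(i_j)^{a_j}\Lambda(i_j)^{b_j}/(a_j!\,b_j!)$ over all forests of size $n$ and all $i_1\leq\dots\leq i_k$ equals
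\[
[t^n]\,\delta^{-d}\,[q^a\theta^b]\,G_{[k]}(1).
\]
Divide this by $n^{d/4}\binom{2n+k}k|\cI_n|$. By Corollary~\ref{cor:tight}, which also gives uniform integrability, the ratio tends to the left side of~\eqref{eq:moments} along the subsequence. By Proposition~\ref{prop:solution}, Lemma~\ref{lem:transfer} with $r=4k-6+d$, and~\eqref{eq:count}, it tends to the right side. For $k=1$ we use $[t^{n+1}]\sigma_IG_I(1)$ instead, which only replaces $(Q,\Lambda)$ by $(Q+1,\Lambda-1)$.

We now take $k=1$ and write $U=U_1$. If $\theta=0$, then $4\eta_I\sqrt{1+\eta_I}=-q$. Lagrange inversion gives $[q^a]\eta_I=-4^{-a}\Gamma(\frac{3a}2-1)/(a!\,\Gamma(\frac a2))$ for $a\geq1$. By the duplication formula,
\begin{equation}\label{eq:Z}
\E[H(U)^a]=\left(\frac2{27}\right)^{a/4}\frac{\Gamma(1+\frac{3a}4)}{\Gamma(1+\frac a2)}.
\end{equation}
These are the moments of $Z$, in agreement with~\cite{Chapuy}.

If $q=0$, then $\psi(\eta_I)^2=\psi(\eta_I-\theta)^2$. The cubic terms in $\eta_I$ cancel, and solving the resulting quadratic equation gives
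\[
1+3\eta_I=\tfrac32\theta+\sqrt{1-\tfrac34\theta^2}.
\]
So all odd moments of $B(U)$ vanish, the first one because $1/\Gamma(0)=0$. For the even moments,
\[
\frac{\E[B(U)^{2r}]}{(2r)!}=\frac{-2\sqrt\pi\,(2/3)^r}{\Gamma(r-\frac12)}\cdot\frac{\Gamma(r-\frac12)}{\Gamma(-\frac12)\,r!}\left(\frac34\right)^r=\frac1{2^rr!}.
\]
Hence \emph{$B(U)$ is standard Gaussian}.

In particular $H(U)$ and $B(U)$ have exponential moments. So do $H(U_j)$ and $B(U_j)$ for any $k$, since the density of $U_j$ is at most $k$. Therefore~\eqref{eq:moments} determines the law of the vector $(H(U_j),B(U_j))_{j\leq k}$. The step function that takes the $j$-th of these values on $(\frac{j-1}k,\frac jk]$ converges uniformly to $(H,B)$, in probability, as $k\to\infty$. The subsequential limit is thus unique, and $(H_n,B_n)\to(H,B)$ in law. \qed

\subsection{The law at a fixed abscissa}

We mark a single abscissa $i$ and forget $\Lambda$. We give an extra weight $e^{\delta^4\omega_1}$ to each of the $(i-Q(i))/2$ vertices that the contour has left by time $i$. We give an extra weight $e^{\delta^4\omega_2}$ to each of the $(2n-i-Q(i))/2$ vertices that it has not yet entered.

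Put $t_r=te^{\delta^4\omega_r}$ for $r=1,2$. Equation~\eqref{eq:kernel} still holds for $|I|=1$, now with $\sigma_I=ts$ and $W_I=G(t_1,x)G(t_2,x)$. The new kernel satisfies
\[
\phi_I^2=s^2\,\frac{t^2}{t_1t_2}\,\phi(t_1,x)\,\phi(t_2,x).
\]

The operator $t\partial_t=-2z(1-z)\delta^{-3}\partial_\delta$ maps $\delta^j\cR$ into $\delta^{j-4}\cR$. On leading terms it acts as $-\frac32\,\partial/\partial(\delta^4)$. Taylor's formula therefore gives
\[
\delta(t_r)=\delta\,\big(\sqrt{m_r}+O(\delta)\big),\qquad m_r=\sqrt{u_r},\qquad u_r=1-\tfrac32\omega_r .
\]
Put $v=\eta+\frac13$. The value of $\eta$ that parametrizes the same $x$ at $t_r$ has no constant term and equals $(v-m_r/3)/m_r+O(\delta)$. By~\eqref{eq:phi},
\[
\phi(t_r,x)=1+\delta^3\psi_r+O(\delta^4),\qquad\psi_r=4\beta_r(\beta_r^2-m_r),\qquad\beta_r=\sqrt{v+2m_r/3}.
\]
As in Proposition~\ref{prop:solution}, we get $\sigma_IG_I(1)=\frac14-\frac34\delta^2(v_*+O(\delta))$. Here $v_*$ is the root of $\psi_1+\psi_2=-2q$ with constant term $\frac13$.

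Fix $a\geq1$, and put $p=3a/4$ and $v_a=[q^a]v_*$. We view $v_a$ as an analytic function of $(u_1,u_2)$ near $(1,1)$. Lemma~\ref{lem:transfer} gives, for all $j,l\geq0$,
\[
\Gamma(p+j+l-\tfrac12)\;\E[H(U)^aU^j(1-U)^l]=C_a\,(-\partial_{u_1})^j(-\partial_{u_2})^lv_a\,(1,1),
\]
where $C_a$ depends only on $a$. Add these identities for $(j+1,l)$ and $(j,l+1)$, and compare Taylor expansions at $(1,1)$. With $\mathcal D=\partial_{u_1}+\partial_{u_2}$, we obtain
\begin{equation}\label{eq:stieltjes}
\E\big[H(U)^a\,(u_1U+u_2(1-U))^{-p-1/2}\big]=C'_a\,\mathcal Dv_a .
\end{equation}

To compute the right side, put $\Sigma=\beta_1+\beta_2$ and $m=m_1+m_2$. From $\beta_1^2-\beta_2^2=\frac23(m_1-m_2)$ we get
\[
\psi_1+\psi_2=\Sigma^3-2m\Sigma .
\]
Moreover $\partial_{u_r}\psi_r=-2/(3\beta_r)$ and $\partial_v\Sigma=\frac12(\beta_1^{-1}+\beta_2^{-1})$. Implicit differentiation gives
\[
\mathcal Dv_*=\frac4{3\,(3\Sigma^2-2m)},\qquad\text{where }\Sigma^3-2m\Sigma=-2q .
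\]
This depends on $(u_1,u_2)$ only through $m$. By homogeneity, $\mathcal Dv_a$ is a constant multiple of $m^{-2p-1}$.

On the other hand, Euler's integral and the evaluation ${}_2F_1(\alpha,\alpha+\frac12;2\alpha+1;y)=\big(\frac{1+\sqrt{1-y}}2\big)^{-2\alpha}$ (see~\cite[\S15.4]{DLMF}) give
\[
\int_0^1\frac{(\tau(1-\tau))^p\,d\tau}{(u_1\tau+u_2(1-\tau))^{p+1/2}}=\frac{\Gamma(p+1)^2}{\Gamma(2p+2)}\left(\frac2m\right)^{2p+1}.
\]
By~\eqref{eq:stieltjes}, the measures $\E[H(\tau)^a]\,d\tau$ and $(\tau(1-\tau))^p\,d\tau$ on $[0,1]$ have proportional moments, so they are proportional. Both densities are continuous, and~\eqref{eq:Z} fixes the constant. Thus, for every $\tau$,
\[
\E[H(\tau)^a]=\big(4\tau(1-\tau)\big)^{3a/4}\left(\frac2{27}\right)^{a/4}\frac{\Gamma(\frac32+\frac{3a}4)}{\Gamma(\frac32)\,\Gamma(1+\frac a2)}
=\big(4\tau(1-\tau)\big)^{3a/4}\,2^{-a/4}\,\frac{\Gamma(\frac56+\frac a4)\,\Gamma(\frac76+\frac a4)}{\Gamma(\frac56)\,\Gamma(\frac76)\,\Gamma(1+\frac a4)} .
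\]
The last equality uses the duplication and triplication formulas. These are the moments of the right side of~\eqref{eq:fixed}, and they determine its law. \qed

\section{Lower path}\label{sec:lower}

\subsection{Proof of Theorem~\ref{thm:gauss}}

Let $i_j=2j-1-\tilde Q_n(j)$ be the abscissa at which the $j$-th up-step of $Q_n$ ends.

\begin{lemma}\label{lem:lindley}
W.h.p., $\max_j|\tilde Q_n(j)-3\tilde P_n(j)-\Lambda_n(i_j)|\leq n^{2/5}$.
\end{lemma}
\begin{proof}
Consider the spine of $i_j$. Then $w_1$ is the $j$-th vertex and $\lambda_1=0$. Hence
\[
\tilde Q_n(j)=h-2,\qquad\Lambda_n(i_j)=\sum_{r=2}^{h-1}(\lambda_r-1)+\lambda_h-1 .
\]
The number $\tilde P_n(j)$ counts the strict ancestors of $w_1$ in $f_n^\flat$. All of them are among $w_2,\dots,w_{h-1}$.

Apply the operation $\flat$ to the subtree rooted at $w_r$, and let $D_r$ be the number of resulting trees that precede the one containing $w_1$. Then $D_1=0$. For $r\geq2$, the vertex $w_r$ becomes an ancestor of $w_1$ exactly when it takes more than $D_{r-1}+\lambda_r$ trees. So put
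\[
\epsilon_r=\mathbf 1\{\kappa_r\geq D_{r-1}+\lambda_r+1\},\qquad o_r=(\kappa_r-D_{r-1}-\lambda_r-1)^+ .
\]
Then $\tilde P_n(j)=\sum_{r=2}^{h-1}\epsilon_r$, and $D_r=D_{r-1}+\lambda_r+1-\kappa_r+o_r$. Summing over $r$ gives the exact identity
\[
\tilde Q_n(j)-3\tilde P_n(j)-\Lambda_n(i_j)=1-\lambda_h-D_{h-1}+\mathcal M_{h-1},\qquad\mathcal M_u:=\sum_{r=2}^u(3-\kappa_r+o_r-3\epsilon_r).
\]
We have $0\leq\lambda_h+D_{h-1}\leq c(f_n)$, which is $\OP(1)$ by Lemma~\ref{lem:step}.

Under $\PP$, condition on the first $r-1$ triples, on $\lambda_r$, and on $\epsilon_r=1$. Then $o_r$ has the law of $\kappa$, since the geometric law is memoryless. So $\mathcal M$ is a martingale, with increments bounded in absolute value by $3+\kappa_r$. Burkholder's inequality with a large exponent gives
\[
\PP\Big(\max_{u\leq n^{0.76}}|\mathcal M_u|>n^{0.39}\Big)=O(n^{-3}).
\]
Since $\max Q_n\leq n^{0.76}$ w.h.p., Lemma~\ref{lem:dom} concludes the proof.
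\end{proof}

We have $|i_j-2j|\leq1+\max Q_n=\OP(n^{3/4})$. By the lemma and Corollary~\ref{cor:tight}, the process in Theorem~\ref{thm:gauss} is at uniform distance $o(1)$ from $B_n$, in probability. The theorem now follows from Section~\ref{sec:moments}. \qed

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}}

\begin{lemma}\label{lem:modulus}
There is $C$ such that, w.h.p., $|Q_n(i')-Q_n(i)|\leq C|i'-i|^{3/4}(\log n)^{1/4}$ for all $i,i'$.
\end{lemma}
\begin{proof}
Suppose that $Q_n$ drops by $r$ within $\ell$ steps after $i$. Then $r\leq\ell$, and $|R_1|+\dots+|R_r|\leq\ell$ on the spine of $i$. By~\eqref{eq:tails}, there is $c\leq1$ such that $\EE e^{-s|R|}\leq e^{-cs^{3/4}}$ for $s\in[0,1]$. Taking $s=(cr/2\ell)^4$ gives
\[
\PP(|R_1|+\dots+|R_r|\leq\ell)\leq e^{s\ell-crs^{3/4}}=e^{-(c/2)^4r^4/\ell^3}.
\]
This is at most $n^{-4}$ when $r\geq C\ell^{3/4}(\log n)^{1/4}$ and $C$ is large. We sum over $\ell\leq2n$ and apply Lemma~\ref{lem:dom}. Rises are treated by reflection.
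\end{proof}

From now on we work on an event of probability tending to $1$. We assume that Lemma~\ref{lem:modulus} holds, that $\max Q_n\leq n^{0.76}$, and that $\max_j|\tilde Q_n(j)-3\tilde P_n(j)|\leq n^{0.51}$. In particular, every run of consecutive down-steps of $Q_n$ has length $O(\log n)$.

Given $i\geq1$, let $j$ be the number of up-steps of $P_n$ completed by time $i$, and put $i^-=i_j$. We have $\tilde P_n(j+1)\leq P_n(i)\leq\tilde P_n(j)+1$, with the convention $\tilde P_n(n+1)=\tilde Q_n(n+1)=0$. Also $i=2j-P_n(i)$ and $i^-=2j-Q_n(i^-)$. Hence, uniformly in $i$,
\begin{equation}\label{eq:shift}
3P_n(i)=Q_n(i^-)+O(n^{0.51}),\qquad0\leq i-i^-=Q_n(i^-)-P_n(i)\leq\max Q_n .
\end{equation}

\emph{Upper bound.} By~\eqref{eq:shift} and Lemma~\ref{lem:modulus},
\[
\max_i|Q_n(i)-3P_n(i)|\leq C(\max Q_n)^{3/4}(\log n)^{1/4}+O(n^{0.51})=\OP\big(n^{9/16}(\log n)^{1/4}\big).
\]
Together with Corollary~\ref{cor:tight} and Section~\ref{sec:moments}, this completes the proof of Theorem~\ref{thm:main}.

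\emph{Lower bound.} Put $\ell=\lfloor\alpha n^{3/4}\rfloor$. Since $Z>0$ almost surely, we can fix $\alpha>0$ so small that $Q_n(I_n)\geq4\ell$ with probability at least $1-\varepsilon/2$, for $n$ large. We look for a stretch of the spine of $I_n$ along which the contour comes down unusually fast.

Let $b=\lfloor\frac1{10}\log_2n\rfloor$. By~\eqref{eq:tails}, for $y\geq1$,
\[
\PP\Big(\sum_{u\leq r}(2|R_u|+1)>y\Big)\leq\frac ry\,\EE[\min(2|R|+1,y)]\leq Cry^{-3/4}.
\]
This is at most $\frac12$ for $y=\ell/b$ and $r=r_0:=\lfloor c(\ell/b)^{3/4}\rfloor$, if $c$ is small. Put $N=br_0$, which has order $n^{9/16}(\log n)^{1/4}$. Any given window of $N$ consecutive indices then satisfies
\begin{equation}\label{eq:fast}
\sum_u(2|R_u|+1)\leq\ell
\end{equation}
with $\PP$-probability at least $2^{-b}\geq n^{-1/10}$. For large $n$, the range $(\ell,2\ell]$ contains at least $n^{1/6}$ disjoint windows. They all fail with probability at most $\exp(-n^{1/15})$. By Lemma~\ref{lem:dom}, w.h.p.\ every spine of length more than $2\ell$ has a window $(r-N,r]\subset(\ell,2\ell]$ satisfying~\eqref{eq:fast}.

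Suppose that $Q_n(I_n)\geq4\ell$, and take such a window on the spine of $I_n$. Let $\tau_u$ be the first time after $I_n$ at which $Q_n$ equals $Q_n(I_n)-u$, and put $i=\tau_r$. Inequality~\eqref{eq:fast} says that $i-\tau_{r-N}\leq\ell$.

We have $Q_n(i)\geq2\ell$. So~\eqref{eq:shift} and Lemma~\ref{lem:modulus} give $i-i^-=\frac23Q_n(i)+o(\ell)\geq\ell$. On the other hand, $r>\ell$ and Lemma~\ref{lem:modulus} give $i-I_n\geq c\,\ell^{4/3}(\log n)^{-1/3}>\max Q_n$. Therefore $I_n\leq i^-\leq\tau_{r-N}$, and so $Q_n(i^-)\geq Q_n(i)+N$. By~\eqref{eq:shift},
\[
3P_n(i)-Q_n(i)\geq N-O(n^{0.51}).
\]
This proves Theorem~\ref{thm:gap}. \qed

\section{Schnyder woods}\label{sec:schnyder}

Let $v_0,v_1,v_2$ be the outer vertices of the triangulation. The tree $T_i$ is rooted at $v_i$ and spans the inner vertices. We write $p_i$ for its parent map, with the convention $p_0(v_1)=v_0$. Indices are taken modulo $3$. We use three known facts.
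\begin{enumerate}
\item[(S1)] The paths $\gamma_0(v),\gamma_1(v),\gamma_2(v)$ from an inner vertex $v$ to the roots of the three trees meet only at $v$. Moreover, each of the directed graphs $T_i\cup T_{i+1}^{-1}\cup T_{i+2}^{-1}$ is acyclic~\cite{Schnyder}. In particular, no edge joins two non-consecutive vertices of $\gamma_i(v)$.
\item[(S2)] In the minimal wood, for every inner vertex $u$, the vertex $p_0(p_1(u))$ is an ancestor of $u$ in $T_0$ (see \cite[Section~4]{BB}, and also~\cite{ABHMS}). It differs from $u$, since there are no multiple edges.
\item[(S3)] There is a bijection from triangulations with $n$ inner vertices to $\cI_n$ under which the contour of $T_0$ is the lower path~\cite{BB}.
\end{enumerate}
Rotating the names of the outer vertices preserves the uniform law, and it permutes the three trees cyclically. We refer to this as \emph{cyclic symmetry}. By (S3), $\max_vh_i(v)=\OP(n^{3/4})$ for each $i$.

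\subsection{The cell decomposition}

A \emph{cell} of length $j\geq0$ is a simple triangulation of a $(j+3)$-gon with a marked boundary vertex, such that every chord is incident to this vertex. If the cell has $m$ inner vertices, we give it the weight $\rho^{m+1}(3/16)^{j-1}$.

\begin{lemma}\label{lem:cells}
These weights define a probability law on cells. Under this law, $\EE e^{-s(j-1)}\leq e^{Cs^{3/2}}$ for $s\in[0,1]$.
\end{lemma}
\begin{proof}
Deleting $v_0$ from a triangulation leaves an arbitrary rooted simple triangulation of a $(c+2)$-gon, where $c$ is the number of children of $v_0$ in $T_0$. By (S3), $G(t,x)$ counts these objects with weight $t^m(tx)^c$, where $m$ is the number of inner vertices of the polygon. The term $1$ stands for a single edge.

Let $K(y)$ count rooted chordless triangulations of an $(e+2)$-gon, $e\geq1$, with weight $\rho^my^e$. Cut a triangulated polygon along its chords. The piece containing the root edge is chordless, and each of its $e+1$ other sides carries an arbitrary triangulation or a single edge. So, at $t=\rho$,
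\[
G=1+G\,K(y),\qquad y=\rho xG .
\]
A cell is a nonempty sequence of chordless pieces whose parameters $e$ add up to $j+1$. Hence cells, counted with weight $\rho^my^{j+1}$, have generating function $K/(1-K)=G-1$.

Now take $x=\frac43\xi$ with $\xi\in[0,1]$, and use~\eqref{eq:pgf}. We find $y=\frac3{16}\omega$, where $\omega=1-2\varsigma^2/(1+\varsigma)$. Since $\rho\,(3/16)^{-2}=3$,
\[
\sum_{\text{cells}}\rho^{m+1}(\tfrac3{16})^{j-1}\omega^{j+1}=3(G-1)=1-\frac{4\varsigma^2}{(1+\varsigma)^2}=1-2(1-\omega)+O\big((1-\omega)^{3/2}\big).
\]
Taking $\omega=1$ proves the first claim, and taking $\omega=e^{-s}$ proves the second.
\end{proof}

Fix an inner vertex $v$, and write $h_i=h_i(v)$. By (S1), its three paths cut the triangulation into three regions. Let $u_0=v,u_1,\dots,u_{h_1}=v_1$ be the vertices of $\gamma_1(v)$. By (S2) and induction, each $p_0(u_r)$ lies on $\gamma_0(v)\setminus\{v\}$, at some distance $j_r\geq0$ from $p_0(u_{r-1})$ in the direction of $v_0$. Thus
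\begin{equation}\label{eq:cells}
j_1+\dots+j_{h_1}=h_0-1 .
\end{equation}

The edges $u_rp_0(u_r)$ cut the region between $\gamma_0(v)$ and $\gamma_1(v)$ into $h_1$ polygons. The $r$-th polygon has $j_r+3$ sides. Its boundary vertices other than $u_r$ form an initial segment of $\gamma_0(u_{r-1})$. By (S1), it is therefore a cell of length $j_r$, with marked vertex $u_r$.

We cut the two other regions in the same way. This gives three sequences of cells, from which the triangulation and $v$ are recovered by gluing. There are $h_0+h_1+h_2$ cells, and $h_0+h_1+h_2-2$ inner vertices lie on the three paths. By~\eqref{eq:cells} and its rotations, the sum of $j-1$ over all cells is $-3$. So \emph{the product of the weights of all the cells is $\rho^{n+2}(3/16)^{-3}$}, whatever the triangulation and the vertex.

\subsection{Proof of Theorem~\ref{thm:schnyder}}

For independent cells, Lemma~\ref{lem:cells} with $s=h^{-2/3}$ gives
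\[
\PP\Big(\sum_{r\leq h}(j_r-1)\leq-6h^{2/3}\log n\Big)\leq Cn^{-6}.
\]
Sum over the at most $n^3$ values of $(h_0,h_1,h_2)$, and use~\eqref{eq:cells}. We find that at most $C\rho^{-n}n^{-3}$ triangulations have a vertex with $h_0-1-h_1\leq-6h_1^{2/3}\log n$. By~\eqref{eq:count}, this is $o(|\cI_n|)$. Hence
\[
\max_v\big(h_1(v)-h_0(v)\big)^+=\OP(n^{1/2}\log n).
\]
By cyclic symmetry, the same bound holds for $h_2-h_1$ and for $h_0-h_2$. These three differences sum to zero, so
\[
\Delta:=\max_{i,j,v}|h_i(v)-h_j(v)|=\OP(n^{1/2}\log n).
\]

It remains to compare distances. Let $m_i(u,v)$ be the height in $T_i$ of the last common ancestor of two inner vertices $u$ and $v$. We claim that
\[
m_0(u,v)\geq m_1(u,v)-\Delta-1 .
\]
This is clear if $m_1(u,v)=0$. Otherwise, the path from $u$ to $v$ in $T_1$ uses only inner vertices, and all of them have $h_1\geq m_1(u,v)$. For each edge $\{w,w'\}$ of this path with $w'=p_1(w)$, (S2) shows that $p_0(w')$ is a common ancestor of $w$ and $w'$ in $T_0$. Hence $m_0(w,w')\geq h_0(w')-1\geq m_1(u,v)-\Delta-1$. The claim follows, because $m_0(u,v)$ is at least the minimum of $m_0(w,w')$ along any chain from $u$ to $v$.

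By cyclic symmetry, $|m_i-m_j|\leq2\Delta+2$ for all $i,j$. Since $d_i(u,v)=h_i(u)+h_i(v)-2m_i(u,v)$, we get $|d_i-d_j|\leq6\Delta+4$.

Finally, by (S3) and Theorem~\ref{thm:main}, the rescaled contour of $T_0$ converges uniformly to $H/3$. So the rescaled tree $T_0$ converges to $\mathcal T$. The two other trees are at Gromov--Hausdorff distance $\OP(n^{-1/4}\log n)$ from it after rescaling. \qed

\end{document}
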